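\documentclass[11pt,a4paper]{article}
\usepackage[mathscr]{eucal}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand\R{\mathbb R}
\newcommand\CC{\mathbb C}
\newcommand\scA{{\mathscr A}}
\newcommand\scB{{\mathscr B}}
\newcommand\scC{{\mathscr C}}
\newcommand\scG{{\mathscr G}}
\newcommand\scL{{\mathscr L}}
\newcommand\scM{{\mathscr M}}
\newcommand\scR{{\mathscr R}}
\newcommand\eps{\varepsilon}
\newcommand\rmd{\mathrm d}
\newcommand\rmi{\mathrm i}
\DeclareMathOperator{\sh}{sh}
\DeclareMathOperator{\ch}{ch}

\title{Non-integrability of the $n$-body problem\\ on every real level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
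\maketitle

\begin{abstract}
For $n\geq4$ and arbitrary positive masses, the planar and the spatial $n$-body problems have no non-constant real-meromorphic or quasianalytic first integral on any real level of the energy and the angular momentum, the zero level included. Moreover, all derivatives of every smooth first integral on a level vanish along the orbits that end in a simultaneous collision of two pairs. The result is sharp: it fails in every non-quasianalytic class, and it fails for three bodies. The proof uses the holonomy of complex phase curves that shrink to the collision.
\end{abstract}

\section{Introduction}

Let $n$ points with positive masses $m_1,\dots,m_n$ move in $\R^d$, where $d=2$ or $d=3$, under their mutual Newtonian attraction. The motion is governed by the Hamiltonian
\begin{equation}
H=\sum_{i=1}^n\frac{|p_i|^2}{2m_i}+V(r),\qquad
V(r)=-\sum_{i<j}\frac{m_im_j}{|r_i-r_j|}.
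\end{equation}
We remove the collisions and fix the centre of mass at the origin. Besides $H$, the system conserves the angular momentum $C=\sum r_i\wedge p_i$, which has $\ell=d(d-1)/2$ components. We denote by $\scM_{h,c}$ the set of \emph{real} states at which $H=h$, $C=c$, and the map $(H,C)$ is a submersion. It is an invariant real-analytic manifold of dimension $D=2d(n-1)-1-\ell$.

Whether further first integrals exist is a classical question. Bruns \cite{Bruns} excluded algebraic ones, see also \cite{JT}, and Poincar\'e \cite{Poincare} excluded those that depend analytically on a small mass parameter. The theories of Ziglin \cite{Ziglin82} and Morales--Ramis \cite{Morales} led to proofs of complex meromorphic non-integrability, by Tsygvintsev \cite{Tsy} for three bodies and by Combot \cite{Combot15} for $n$ bodies.

An integral may exist on one level without existing on the whole phase space. Fixed levels of the planar problem were treated by Combot \cite{Combot12} for equal masses. For all masses and $n\geq3$, Maciejewski, Przybylska and Combot \cite{MPC} proved that on a level $(h,c)\neq(0,0)$ there is no complete set of commuting first integrals rational in the positions, momenta and mutual distances.

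These Galoisian results concern the complexified system. A real-analytic function on $\scM_{h,c}$ extends only to an uncontrolled neighbourhood of the real level, which need not contain the complex loops used in the proofs. Nor can one appeal to chaotic motions if $h\geq0$, because then the moment of inertia is strictly convex in time and no orbit is recurrent. Indeed, scattering regions carry many first integrals, see \cite{SK}, and \cite{KT} for the $n$-centre problem. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $d\in\{2,3\}$ and $n\geq4$. For all positive masses and all real $(h,c)$:
\begin{enumerate}
\item every real-meromorphic first integral on $\scM_{h,c}$ is constant;
\item a Denjoy--Carleman class contains a non-constant first integral on $\scM_{h,c}$ if and only if it is not quasianalytic.
\end{enumerate}
\end{theorem}

These classes of functions are defined in the next section. For $n\geq4$, the first statement contains the theorem of \cite{MPC} for real $(h,c)$, see Remark~\ref{rem:rational}. It also covers the level $(0,0)$ and the spatial problem, and it excludes even a single integral, with no assumption of commutation or rotational invariance.

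The obstruction already appears in finite smoothness, and it can be located. Let $\scC\subset\scM_{h,c}$ be the union of the orbits that tend, in finite positive time, to a configuration in which $r_1=r_2$, $r_3=r_4$, and no other two bodies coincide.

\begin{theorem}\label{thm:flat}
Under the same assumptions, $\scC$ is not empty. For every point $z$ of a dense subset of $\scC$ and every $j\geq1$ there is an integer $k$ such that the derivatives of orders $1,\dots,j$ of each $C^k$ first integral on $\scM_{h,c}$ vanish at $z$. Consequently, all derivatives of positive order of a $C^\infty$ first integral vanish on the whole of $\scC$.
\end{theorem}

The assumption $n\geq4$ cannot be dropped.

\begin{proposition}\label{pro:three}
If $d=2$, $n=3$, $h\geq0$ and $c\neq0$, then there are two rotation-invariant real-analytic first integrals on $\scM_{h,c}$ which commute and are independent on an open dense set.
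\end{proposition}

So on these levels the three-body problem is integrable in the sense of \cite{MPC}, once rational functions are replaced by real-analytic ones. The three-body levels with $h<0$ or $c=0$ are not treated here.

Our proof starts from a known feature of simultaneous binary collisions. Mart\'inez and Sim\'o \cite{MS} found that the passage near them is only of class $C^{8/3}$. Duignan and Dullin \cite{DD1,DD2} proved this for the collinear and planar four-body problems. They traced it to the first term coupling the two binaries, which prevents the construction of a full set of smooth local integrals. We show that this term obstructs every integral. The idea of obtaining real non-integrability from complex loops close to the real domain goes back to Ziglin \cite{Ziglin97}, and total collisions were used for a similar purpose by Shibayama \cite{Shibayama}. The argument has three steps.
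\begin{enumerate}
\item After rescaling, an orbit passing near the collision becomes a complex cubic curve. The holonomy along a loop in this curve is a Hamiltonian map close to the identity. To leading order, its Hamiltonian is a period of the coupling term.
\item These Hamiltonians and their Poisson brackets give vector fields that span the tangent space of the level. This rests on an explicit calculation with Beta integrals.
\item A first integral takes the same value before and after the real passage. By the Picard--Lefschetz formula, it is then invariant under the holonomy along loops that span the homology of the cubic.
\end{enumerate}

\section{First integrals on a real level}

\begin{definition}
A function on $\scM_{h,c}$ is \emph{real-meromorphic} if near each point it is a quotient of two complex-valued real-analytic functions. Given a positive, non-decreasing, logarithmically convex sequence $(M_k)$, the corresponding \emph{Denjoy--Carleman class} consists of the smooth functions that satisfy, locally in analytic charts, $|\partial^\alpha F|\leq a^{|\alpha|+1}|\alpha|!\,M_{|\alpha|}$ for some $a>0$. The class is \emph{quasianalytic} if its germs are determined by their Taylor series. A differentiable or real-meromorphic function $F$ is a \emph{first integral} if $X_HF=0$.
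\end{definition}

Such a class is stable under composition with analytic maps. If it is not quasianalytic, it contains non-negative bump functions with arbitrarily small support \cite[Section~1.3]{Hormander}.

\begin{remark}\label{rem:rational}
The complex level considered in \cite{MPC} is an irreducible variety of dimension $D$, by Section~2 of that paper. Hence $\scM_{h,c}$ is Zariski dense in it, and a non-constant rational first integral restricts to a non-constant real-meromorphic one.
\end{remark}

Throughout, $I=\sum m_i|r_i|^2$.

\begin{proposition}\label{pro:conn}
The manifold $\scM_{h,c}$ is connected if $n\geq4$, and also if $d=2$, $n=3$ and $h\geq0$.
\end{proposition}

\begin{proof}
For a configuration $r$, non-collinear if $d=3$, the minimum of $H$ over the momenta with $C=c$ is $V_c=V+\frac12c\cdot\mathbb I^{-1}c$. Here $\mathbb I$ is the inertia tensor, and $\mathbb I=I$ in the plane. Over the set $\{V_c<h\}$ the level is a bundle of spheres of positive dimension. The remaining states form sets of dimension at most $d(n-1)$ (those with $V_c=h$) and $4n-4$ (collinear configurations in space). These dimensions are less than $D$, so it suffices to prove that $\{V_c<h\}$ is connected.

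Let $d=2$. For $s$ in the sphere $I=1$, the numbers $\lambda>0$ with $V_c(\lambda s)<h$ form an interval. It is non-empty exactly when $-V(s)>\sqrt{\max(0,-2hc^2)}$. For $h\geq0$ this is no restriction. In general, $-V$ is positive, subharmonic in the mass metric and homogeneous of degree $-1$. Its spherical Laplacian is therefore at least $-(2n-5)V>0$, and it has no local maximum on the sphere. Thus each component of the admissible set of shapes has a collision in its closure. For $n\geq4$ the collision set is a connected union of subspheres of codimension two. Adding it to the admissible set gives a connected open set, and removing it again does not disconnect that set.

Let $d=3$ and take a generic $r$ with $V_c<h$. Rotate it, without increasing $V_c$, until $c$ lies along the axis of the greatest moment of inertia. Then contract $r$ along this axis. This preserves $c\cdot\mathbb I^{-1}c$ and does not increase $V$, so we reach the planar region. In that region the collinear configurations have codimension $n-2\geq2$ and can be avoided.
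\end{proof}

We shall twice compare the system with a free motion. Multiplying the momenta by $\sqrt G$ turns the level $(h,c)$ into the level $(Gh,\sqrt G\,c)$ of the problem with gravitational constant $G$.

\begin{lemma}\label{lem:free}
For $N\geq3$ positive masses there is a planar free motion $Z_j(t)$, with centre of mass at the origin and zero angular momentum, such that the polynomials $|Z_j(t)-Z_l(t)|^2$, $j<l$, have degree two, no real roots, and pairwise no common roots. Its states are regular points of the angular momentum, both in the plane and in space.
\end{lemma}

\begin{proof}
Identify the plane with $\CC$ and put $Z_j=y_j+t(y_j^2+a+\rmi u_j)$. Here $y,u$ are real, $\sum m_jy_j=\sum m_ju_j=\sum m_jy_ju_j=0$, and the real constant $a$ makes the total momentum zero. For a generic choice, the $y_j$ are distinct, and so are the $u_j$ and the sums $y_j+y_l$. The roots are given by $-1/t=y_j+y_l\pm\rmi(u_j-u_l)/(y_j-y_l)$. The positions and velocities do not lie on one line, so no infinitesimal rotation fixes the state.
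\end{proof}

\begin{proposition}\label{pro:smooth}
For $n\geq4$, each non-quasianalytic class contains a first integral on $\scM_{h,c}$ which is not identically zero and vanishes on all orbits that end in a collision.
\end{proposition}

\begin{proof}
Take $G$ small. Apply Lemma~\ref{lem:free} to the centre of mass of the first two bodies and the other $n-2$ bodies. Put the first two on a circular orbit about their centre, with radius of order $G$. This binary has negative energy of order one and angular momentum of order $G$. By the implicit function theorem, we can adjust its energy and the state of the $N=n-1$ points so as to lie on the level $(Gh,\sqrt G\,c)$.

Suppose that the binary stays nearly circular and that the other distances exceed a small multiple of $1+|t|$. As long as this holds, the velocities of the $N$ points change by $O(G)$, the energy of the binary by $O(G^2)$, and its angular momentum by $O(G^3)$. Hence it holds for all $t\in\R$, uniformly for initial states in an open subset of the level.

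Let $\chi\geq0$ be a bump function of the class supported in this subset, and let $F(z)$ be the integral of $\chi$ along the orbit of $z$. The orbits through the support of $\chi$ are complete and leave every compact set uniformly. So their union is closed, and the integration is locally over a bounded time interval. Thus $F$ belongs to the class and has the stated properties.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:three}]
We use Sundman's theorem \cite[Chapter~1]{SM}: for $c\neq0$ the only singularities are binary collisions, and the solutions continued through them exist for all real times. They depend analytically on the initial state if Levi-Civita variables are used near the collisions.

We have $\ddot I=4h-2V>0$. The function $I(t)$ cannot be monotone, since it would then be bounded on a half-line, on which $\ddot I$ would have a positive lower bound. So $\dot I$ has exactly one zero. In the regularised variables $\dot I$ is analytic, and its derivative along the flow is positive, also at a collision. Hence the state at this zero depends analytically on the initial state. Let $F_1,F_2$ be the values at this state of $f_1=|r_1-r_2|^2/I$ and $f_2=|r_1-r_3|^2/I$. They are analytic, rotation-invariant first integrals.

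The section $\Sigma=\scM_{h,c}\cap\{\dot I=0\}$ projects submersively onto $\{V_c<h\}$, so $F_1,F_2$ are independent at some point. Since they commute with $H$ and $C$ on the level, their bracket does not depend on how they are extended off it. At points of $\Sigma$ we may therefore take $\rmd F_i=\rmd f_i+\beta_i\,\rmd\dot I$. The functions $f_1,f_2,\dot I$ commute, because $\dot I$ generates dilations. Hence $\{F_1,F_2\}$ vanishes on $\Sigma$, and by invariance on an open set. Analyticity and Proposition~\ref{pro:conn} finish the proof.
\end{proof}

\section{Two binaries and collision solutions}

From now on $n\geq4$. Put $r_2-r_1=\alpha_1x_1$ and $r_4-r_3=\alpha_2x_2$, where
\[
\alpha_1^3=\tfrac92(m_1+m_2),\qquad \kappa_1=\frac{\alpha_1^2m_1m_2}{m_1+m_2},
\]
and $\alpha_2,\kappa_2$ are defined likewise from $m_3,m_4$. Let $Z_1,Z_2$ be the centres of mass of the two pairs, $Z_3,\dots,Z_{n-2}$ the positions of the other bodies, and $R=Z_2-Z_1$. The points $Z_j$, with momenta $P_j$, form the \emph{outer} $(n-2)$-body problem. We denote its potential, energy and angular momentum by $V_0$, $H_0$ and $C_0$. Then
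\begin{equation}
H=K_1+K_2+H_0(Z,P)+W_1(x_1,Z)+W_2(x_2,Z)+W_{12}(x_1,x_2,R),
\end{equation}
where $K_i=\kappa_i\bigl(\frac12|\dot x_i|^2-\frac2{9|x_i|}\bigr)$. The functions $W_1,W_2,W_{12}$ are analytic at $x_1=x_2=0$, with $W_i=O(|x_i|^2)$ and $W_{12}=O(|x_1|^2|x_2|^2)$. Linear terms are absent because we expand about centres of mass. The lowest term of $W_{12}$ is $-6\kappa_1\kappa_2Q$, where
\begin{equation}\label{eq:Q}
Q(x_1,x_2,R)=\tfrac1{24}(x_1\cdot\nabla_R)^2(x_2\cdot\nabla_R)^2|R|^{-1}.
\end{equation}
For complex vectors, $|x|$ means a branch of $\sqrt{x\cdot x}$, while $\|x\|$ is the Hermitian norm.

We need Kepler elements that remain regular on rectilinear orbits. We omit the index $i$. Let $|e|=1$, $b\cdot e=0$, $\sh s=\sinh(\sqrt\eta s)/\sqrt\eta$ and $\ch s=\cosh(\sqrt\eta s)$. The Levi-Civita parametrisation of the Kepler motion reads
\begin{equation}\label{eq:kepler}
\begin{gathered}
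x=(\sh^2s-|b|^2)\,e+2\sqrt{1+\eta|b|^2}\,\sh s\,\ch s\;b,\\
|x|=|b|^2+(1+2\eta|b|^2)\sh^2s,\qquad \sigma=3\int_0^s|x|\,\rmd s,
\end{gathered}
\end{equation}
where $\sigma$ is the time since the pericentre. The energy is $K=\frac29\kappa\eta$, and the angular momentum is $e\wedge\pi$ with $\pi=-\frac23\kappa\sqrt{1+\eta|b|^2}\,b$. On the section $s=0$ we have $\kappa\dot x\cdot\rmd x=\pi\cdot\rmd e$. Hence the symplectic form is $\rmd K\wedge\rmd\sigma+\rmd\pi\wedge\rmd e$, first for $b\neq0$ and then for $b=0$ by continuity. So $(\sigma,K)$ and $(e,\pi)\in T^*S^{d-1}$ are local canonical variables wherever $|x|\neq0$. We call these variables of the two binaries \emph{inner}. Formulae \eqref{eq:kepler} are invariant under the scaling
\begin{equation}\label{eq:scale}
(x,s,\sigma,K,e,\pi)\mapsto(\eps^2x,\eps s,\eps^3\sigma,\eps^{-2}K,e,\eps\pi).
\end{equation}

Along a solution we put $\tau_i=t-\sigma_i$ and $\xi=(\tau_i,K_i,e_i,\pi_i,Z,P)$. By \emph{collision data} we mean a real value $\xi_*$ with $Z$ free of collisions and
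\[
\tau_i=0,\qquad\pi_i=0,\qquad K_1+K_2+H_0=h,\qquad C_0=c.
\]

\begin{proposition}\label{pro:passage}
For all collision data $\xi_*$ there are $\delta,T>0$ with the following properties.
\begin{enumerate}
\item There are real solutions $\xi^\pm(t)$, $0<\pm t\leq T$, which tend to $\xi_*$ as $t\to0$ and depend continuously on $\xi_*$. Every orbit in $\scC$ is the orbit of some $\xi^-$. If $e_1\wedge R\neq0$, then the states $z_\pm$ of $\xi^\pm$ at $t=\pm T$ belong to $\scM_{h,c}$.
\item Let $t_0\to\pm0$, and let complex initial values $\xi(t_0)=\xi_*+O(|t_0|^{1/3})$ satisfy $|\tau_i|\leq|t_0|/5$ and $\|\pi_i\|\leq\delta|t_0|^{1/3}$. Then the solution exists for real $t$ between $t_0$ and $\pm T$, and it ends at $z_\pm+O(|t_0|^{1/3})$. The derivative of the end point with respect to $\xi(t_0)$ is bounded, and so is its inverse.
\end{enumerate}
\end{proposition}

\begin{proof}
Use a cotangent chart for $(e_i,\pi_i)$. Let $\Omega_t$ be the convex complex domain in which $|\tau_i|<|t|/4$, $\|\pi_i\|<2\delta|t|^{1/3}$, and the other variables are within $\delta$ of those of $\xi_*$. We take the branch of $s_i$ that continues the real cube root of $t$. By \eqref{eq:scale}, for small $\delta$ and $T$ the $x_i$ are holomorphic and $O(|t|^{2/3})$ on the domain twice as large. There $W=W_1+W_2+W_{12}=O(|t|^{4/3})$.

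The equations for $\xi$ are Hamiltonian with Hamiltonian $H_0+W$. By the Cauchy estimates, the first derivatives of $W$ are $O(|t|^{1/3})$ on $\Omega_t$, and the second ones are $O(|t|^{-2/3})$. The inner components of $\xi$ thus change by $O(|t|^{4/3})$ and the outer ones by $O(|t|)$, so the solutions in question remain in $\Omega_t$. The Lipschitz constant is integrable at $t=0$. Picard iteration and Gronwall's inequality give the existence, uniqueness in $\Omega_t$ and continuous dependence of $\xi^\pm$, as well as statement~2.

On an orbit in $\scC$ with collision at $t=0$, each $x_i$ solves Kepler's equation with a perturbation $O(|x_i|)$, and $(Z,P)$ converges. For a collision under a bounded perturbation, $K_i$ and $x_i/|x_i|$ have finite limits and $|x_i|/|t|^{2/3}\to1$, see \cite{Sperling}. The angular momentum of the binary tends to zero and has derivative $O(|x_i|^2)$. Hence $\pi_i=O(|t|^{7/3})$ and $\sigma_i/t\to1$. So $\xi(t)$ tends to some collision data within $\Omega_t$, and it coincides with the corresponding $\xi^-$.

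Finally, at a critical point of $(H,C)$ a non-trivial combination of $X_H$ and infinitesimal rotations vanishes, and then it vanishes along the whole orbit. This is impossible if $|x_1|$ varies and $x_1\wedge R\neq0$.
\end{proof}

To the order that we shall use, the coupling of the binaries involves the outer problem only through $R$. The next lemma, proved in Appendix~\ref{app:obs}, shows that this is enough.

\begin{lemma}\label{lem:obs}
At the points of a dense subset of the real set $\{C_0=c\}$, the differentials of $R$ and of its derivatives $R^{(j)}$ along the flow of $H_0$ span the cotangent space of the outer phase space. Unless $(d,n,c)=(3,4,0)$, these points can be taken to be regular points of $C_0$.
\end{lemma}

\section{Holonomy along complex phase curves}

We substitute \eqref{eq:scale} in both binaries, replace $t$ by $\eps^3t$, and keep the names of the variables. The system now has the Hamiltonian and the Poisson bracket
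\begin{equation}\label{eq:scaled}
\begin{gathered}
\mathcal H=\eps^2H=K_1+K_2+\eps^2H_0+\eps^6(\widetilde W_1+\widetilde W_2)+\eps^{10}\widetilde W_{12},\\
\{\cdot,\cdot\}=\{\cdot,\cdot\}_{\mathrm{in}}+\eps\{\cdot,\cdot\}_{\mathrm{out}}.
\end{gathered}
\end{equation}
The functions $\widetilde W$ are holomorphic in $\eps$, and $\widetilde W_{12}=-6\kappa_1\kappa_2Q$ at $\eps=0$. The angular momentum is $C=C_0+\eps(e_1\wedge\pi_1+e_2\wedge\pi_2)$.

For $\eps=0$ and $K_1=K_2=0$ we have $\sigma_i=\varphi_i(s_i):=s_i^3+3|b_i|^2s_i$. The difference $\tau=\sigma_1-\sigma_2$ is conserved, so the complex phase curve is the cubic
\begin{equation}
\Gamma_\tau=\{(s_1,s_2)\in\CC^2:\ \varphi_1(s_1)-\varphi_2(s_2)=\tau\},\qquad \rmd t=\rmd\varphi_1=\rmd\varphi_2 .
\end{equation}
We use only smooth curves $\Gamma_\tau$. Paths in $\Gamma_\tau$ will avoid the \emph{collision points}, where $\varphi_1'\varphi_2'=0$, but homology is always that of the unpunctured curve. Integrating \eqref{eq:scaled} along the time path given by a path $\gamma$ defines a map $\Phi_\gamma$. It is holomorphic for small $\eps$ and for states near the initial point of $\gamma$. It preserves $\mathcal H$, $C$ and the bracket.

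For a loop $\gamma$ we define the \emph{period}
\begin{equation}\label{eq:period}
S_\gamma=\int_\gamma\widetilde W_{12}\bigl(x_1(t),x_2(t),R+tv,\eps\bigr)\,\rmd t,
\end{equation}
where $x_i(t)$ are the Kepler motions with given inner variables at $t=0$. It is a holomorphic germ in the inner variables, $R$, $\eps$, and an auxiliary vector $v$ near $0$. By \eqref{eq:kepler} the integrand is holomorphic at the collision points, so $S_\gamma$ depends only on the homology class of $\gamma$. We extend it linearly to $H_1(\Gamma_\tau,\CC)$. The periods are invariant under the group $\scG$ generated by the rotations and the shifts
\[
(\sigma_1,\sigma_2,R)\mapsto(\sigma_1+a,\sigma_2+a,R+av).
\]
For a function $\phi$ of these variables, $\phi^\sharp$ denotes the function on the phase space obtained by putting $v=\eps^3R^{(1)}$. A \emph{formal series} is a power series in $\eps$ whose coefficients are holomorphic on a common neighbourhood of the point considered.

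\begin{proposition}\label{pro:hol}
For a loop $\gamma$, the Taylor series of $\Phi_\gamma$ in $\eps$ is the time-one map of a formal Hamiltonian $\eps^{10}\widehat S_\gamma$, where $\widehat S_\gamma=S_\gamma^\sharp+O(\eps^5)$.
\end{proposition}

\begin{proof}
First omit $\widetilde W_{12}$. With $M$ the outer mass matrix, the equations are
\begin{align*}
\ddot x_i&=-\frac{2x_i}{9|x_i|^3}-\frac{\eps^6}{\kappa_i}\nabla_{x_i}\widetilde W_i(x_i,Z),\\
M\ddot Z&=-\eps^6\nabla V_0(Z)-\eps^{10}\nabla_Z(\widetilde W_1+\widetilde W_2),\qquad M\dot Z=\eps^3P.
\end{align*}
Let $Z^0$ be the solution of the outer problem with the same initial data. It is holomorphic in a large disc of the $t$-plane. Let $x_i^0$ solve the first equation with $Z=Z^0$, and let $Z^i$ solve
\[
M\ddot Z^i=-\eps^6\nabla^2V_0(Z^0)Z^i-\nabla_Z\widetilde W_i(x_i^0,Z^0)
\]
with zero initial data. By Gronwall's inequality, along $\gamma$ we have
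\[
x_i=x_i^0+O(\eps^{16}),\qquad Z=Z^0+\eps^{10}(Z^1+Z^2)+O(\eps^{20}),
\]
and the same holds for the time derivatives.

We claim that $x_i^0$ and $Z^i$ are single-valued along $\gamma$. The equation for $x=x_i^0$ is Kepler's equation with a holomorphic perturbing force $f(x,t)=O(\eps^6)$. Let $\varrho=|x|$, let $E$ and $L$ be the Kepler energy and the Laplace vector per unit mass, and let a prime denote $\varrho\,\rmd/\rmd t$. The classical Sperling--Burdet equations are
\begin{gather*}
x''=2Ex-L+\varrho^2f,\qquad \varrho''=2E\varrho+\tfrac29+\varrho\,x\cdot f,\qquad t'=\varrho,\\
E'=x'\cdot f,\qquad L'=2(x'\cdot f)x-(x\cdot f)x'-(x\cdot x')f .
\end{gather*}
They have no singularity at $\varrho=0$. For $\eps=0$ their solutions are entire functions of the new time, which is $3s_i$. For small $\eps$ the solutions are therefore holomorphic in a disc containing the projection of $\gamma$. So are $Z^i$ and $\dot Z^i$, which satisfy a linear system with holomorphic coefficients in that disc. The lift of the closed time path to the disc ends near its starting point, at the same value of $t$. As $t'\neq0$ there, the lift is closed. This proves the claim. Hence, without $\widetilde W_{12}$, we have $\Phi_\gamma=\mathrm{id}+O(\eps^{16})$.

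Now restore $\widetilde W_{12}$ and regard its coefficient $\eps^{10}$ as an independent parameter. By variation of constants, the first-order change of the flow is generated by the integral of $\widetilde W_{12}$ along the solutions just considered. On them, $x_i(t)$ is Keplerian up to $O(\eps^6)$, and $R(t)=R+\eps^3tR^{(1)}+O(\eps^6)$. Thus
\[
\Phi_\gamma=\mathrm{id}+\eps^{10}X_{S_\gamma^\sharp}+O(\eps^{16}).
\]
The formal logarithm of $\Phi_\gamma$ preserves the form $\omega_{\mathrm{in}}+\eps^{-1}\omega_{\mathrm{out}}$, so it is locally Hamiltonian. Contraction with this form loses at most one power of $\eps$.
\end{proof}

The central calculation of the paper is contained in the next lemma. It is proved in Appendix~\ref{app:rank}.

\begin{lemma}\label{lem:rank}
Fix a real $R\neq0$. For $(e_1,e_2)$ in an open dense subset of $S^{d-1}\times S^{d-1}$, the vectors $e_1,e_2,R$ are pairwise non-parallel and the following holds for $\eps=0$. At a point with $\tau=1$, $K_i=0$, $\pi_i=0$ and $v=0$, the differentials of the periods and of their iterated inner brackets span the annihilator of the tangent space to the $\scG$-orbit.
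\end{lemma}

We call collision data \emph{generic} if they satisfy the conclusions of Lemmas~\ref{lem:obs} and~\ref{lem:rank}. Such data exist and are dense. We fix generic data $\xi_*$ and make three choices.

First, take a ball $\mathbb B\subset\CC^2$ centred at $0$ such that, for $|\tau|\leq2$ and small $b_i$, the curves $\Gamma_\tau$ are transverse to its boundary and to all larger spheres. This is possible by the homogeneity of $s_1^3-s_2^3$.

Second, for $|\tau|<2$ let $q_\pm(\tau)\in\Gamma_\tau$ be the point with $\sigma_1=\pm\Lambda$, $\sigma_2=\pm\Lambda-\tau$, and both $s_i$ close to $\pm\Lambda^{1/3}$. Take $\Lambda\geq10$ so large that these points lie outside $\mathbb B$.

Third, take small real vectors $b_i\perp e_i$ in the plane spanned by $e_i$ and $R$, with $0<|b_1|<|b_2|$. They should be so small that the conclusion of Lemma~\ref{lem:rank} persists at the corresponding $\pi_i$, and that $\|\pi_i\|<\delta$.

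Let $z_*$ be the rescaled state given by $q_-(1)$, by $K_i=0$, by these $\pi_i$, and by the values of $e_i,Z,P$ in $\xi_*$.

\begin{proposition}\label{pro:algebra}
Let $\scA$ be a set of formal series at $z_*$ which is closed under the bracket, under substitution into holomorphic functions, and under division by $\eps$ whenever this is possible. Suppose that $\scA$ contains $\eps$, $\mathcal H$, and $\widehat S_\gamma$ for a family of loops spanning $H_1(\Gamma_1,\CC)$. Then $\scA$ has $D$ elements whose values at $\eps=0$ have independent differentials at $z_*$.
\end{proposition}

\begin{proof}
The components of $R$ commute with each other, so
\[
\{\phi^\sharp,\psi^\sharp\}=\{\phi,\psi\}_{\mathrm{in}}^\sharp+O(\eps^4).
\]
Consider the germs $\phi$ for which $\scA$ contains a series $\phi^\sharp+O(\eps^4)$. They form a set closed under inner brackets and substitution, and by Proposition~\ref{pro:hol} they include all periods. By Lemma~\ref{lem:rank} and the implicit function theorem, they include every $\scG$-invariant germ.

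Let $\scA_0$ be the set of values at $\eps=0$ of the elements of $\scA$. It contains each rotation-invariant germ in $(\tau,K_i,e_i,\pi_i,R)$, because such a germ becomes $\scG$-invariant when $R$ is replaced by $R-\sigma_1v$. Moreover, $\scA$ contains a series $K_1+K_2+O(\eps^4)$. Subtracting it from $\mathcal H$ and dividing by $\eps^2$, we obtain a series $\widehat H_0=H_0+O(\eps^2)$ in $\scA$. For $\phi\in\scA$ we have
\[
\eps^{-1}\{\phi,\widehat H_0\}=\{\phi,H_0\}_{\mathrm{out}}+O(\eps),
\]
so $\scA_0$ is stable under differentiation along the outer flow. Hence it contains $e_k\cdot R^{(j)}$ for $1\leq k\leq d$ and $j\geq0$, where $e_3=e_1\times e_2$ if $d=3$.

The functions listed are invariant under rotations and under a common shift of $\sigma_1,\sigma_2$. Suppose that their differentials annihilate a tangent vector at $z_*$. After subtracting an infinitesimal rotation and shift, we may assume that its inner part is zero. It is then annihilated by all $\rmd R^{(j)}$, and so it vanishes by Lemma~\ref{lem:obs}. The common kernel thus has dimension $1+\ell$, and the rank is $D$.
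\end{proof}

\section{Proof of the theorems}

We keep the generic data $\xi_*$ and the choices made above. By Proposition~\ref{pro:passage} we have $z_-\in\scC$, and the orbits with generic data are dense in $\scC$. Since the flow is analytic, it suffices to prove Theorem~\ref{thm:flat} at $z_-$.

\subsection{Transport of a first integral to the collision}

The level is given by $\mathcal H=\eps^2h$ and $C=c$. At $\eps=0$ these equations become $K_1+K_2=0$ and $C_0=c$, and they are independent at $z_*$ unless $(d,n,c)=(3,4,0)$.

In that case $R\cdot C_0$ vanishes identically. We then keep the two components of $C$ orthogonal to the value of $R$ at $z_*$, and replace the third one by
\[
\eps^{-1}R\cdot C=R\cdot(e_1\times\pi_1+e_2\times\pi_2).
\]
For $\eps\neq0$ this does not change the level. For $\eps=0$ the new equations hold at $z_*$ by the choice of the $b_i$, and they are independent there.

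In all cases the equations at $\eps=0$ do not involve $\sigma=(\sigma_1,\sigma_2)$. We can therefore solve them for $K_2$ and $\ell$ further coordinates, holomorphically in $\eps$ and uniformly for $\sigma$ in the bidisc $\Delta_\pm=\{|\sigma_i\mp\Lambda|<2\}$. The free coordinates are $\sigma$, $K_1$ and a list $y$ of the remaining ones. Put
\begin{equation}
K_1=\eps^2K_1^*+\eps^3u_1,\qquad y=y_*+\eps^3(u_2,\dots,u_{D-2}),
\end{equation}
where $K_1^*,K_2^*$ are the energies in $\xi_*$ and $y_*$ is the value of $y$ at $z_*$. Then $K_2=\eps^2K_2^*+O(\eps^3)$. Thus $(\sigma,u)\in\Delta_\pm\times\CC^{D-2}$ are coordinates on the complexified level. All statements below are meant on compact subsets of these domains, for sufficiently small $\eps>0$.

Undo the scaling and assign to the state $(\sigma,u)$ the time $t_0=\pm\Lambda\eps^3$. By the second part of Proposition~\ref{pro:passage}, the flow up to the time $\pm T$ gives holomorphic maps
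\[
\Psi_\pm(\sigma,u)=z_\pm+O(\eps)
\]
into the complexified level, which are real at real points. Fix real-analytic charts of the level centred at $z_\pm$. The Jacobian matrices of $\Psi_\pm$ and their inverses are bounded by a power of $1/\eps$.

A family of holomorphic functions depending on $\eps$ is called \emph{moderate} if it is bounded by a power of $1/\eps$, and \emph{negligible} if it is $O(\eps^N)$ for every $N$. We treat two cases together.

\emph{Meromorphic case.} Let $F$ be a real-meromorphic first integral. Write $F=A_\pm/B_\pm$ with holomorphic germs $A_\pm,B_\pm$ at $z_\pm$.

\emph{Smooth case.} Suppose that Theorem~\ref{thm:flat} fails at $z_-$ for some $j$. Then for each $k>j$ there is a $C^k$ first integral $F_k$ whose derivatives of orders $1,\dots,j$ at $z_-$ form a vector of norm one. Let $A_\pm$ be its Taylor polynomials of degree $k-1$ at $z_\pm$, and put $B_\pm=1$. We let $k=k(\eps)$ tend to infinity so slowly that the moduli of the coefficients of $A_\pm$ have sum at most $\eps^{-1/2}$, and that $|F_k-A_\pm|\leq\eps^{k/4}$ on the real balls of radius $\eps^{1/2}$ about $z_\pm$.

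In both cases put $F_\pm=(A_\pm/B_\pm)\circ\Psi_\pm$. The sign $\doteq$ will mean equality in the meromorphic case, and equality up to a negligible family in the smooth case. This relation obeys the identity principle: if it holds on a non-empty open set, or on a non-empty open set of real points, then it holds throughout a connected domain. In the smooth case this follows from the two-constants theorem, applied to moderate families in one variable at a time.

\subsection{From the real passage to complex loops}

Let $\gamma$ be a path in $\Gamma_\tau$ from $q_-(\tau)$ to $q_\pm(\tau)$. The map $\Phi_\gamma$ changes $K_1$ and $y$ by $O(\eps^3)$. In the coordinates $(\sigma,u)$ it is therefore holomorphic at $\eps=0$, for $\sigma$ near $(-\Lambda,-\Lambda-\tau)$ and all $u$. We call $\gamma$ \emph{good} if
\begin{equation}\label{eq:good}
F_\pm\circ\Phi_\gamma\doteq F_- .
\end{equation}

\begin{lemma}\label{lem:good}
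The classes of the good loops span $H_1(\Gamma_1,\CC)$.
\end{lemma}

\begin{proof}
The real points of $\Gamma_1$ form one branch, which is a graph over the $s_1$-axis. It contains no collision point, as $b_i\neq0$. Let $\gamma_0$ be its arc from $q_-(1)$ to $q_+(1)$. For real $(\sigma,u)$, the points $\Psi_-(\sigma,u)$ and $\Psi_+(\Phi_{\gamma_0}(\sigma,u))$ lie on one real collision-free orbit in $\scM_{h,c}$. So \eqref{eq:good} holds at real points, and $\gamma_0$ is good.

The polynomial $\varphi_1-\varphi_2$ is a Morsification of $s_1^3-s_2^3$, with four distinct critical values $\pm2\rmi|b_1|^3\pm2\rmi|b_2|^3$. When $\tau$ moves in the disc $|\tau|<2$ and avoids these values, the collision points and $q_\pm(\tau)$ stay distinct. Paths can thus be transported with $\tau$ without meeting collision points. The corresponding maps $\Phi_\gamma$ are analytic continuations of one another, so good paths remain good. Also, a good path to $q_+(1)$ followed by the inverse of another one is a good loop.

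We use the following facts about a Morsification of an isolated singularity \cite[Chapters~1--3]{AGV}. A distinguished system of vanishing cycles $\delta_1,\dots,\delta_4$ is a basis of the homology of $\Gamma_1\cap\mathbb B$, which is that of $\Gamma_1$. Its intersection graph is connected. Transport around the $j$-th critical value adds $\pm(\gamma\cdot\delta_j)\delta_j$ to a cycle $\gamma$, or to a path $\gamma$ with ends outside $\mathbb B$.

The projective closure of $\Gamma_1$ is a smooth cubic, in which the real branch closes up. The holomorphic differential $\rmd s_1/\varphi_2'(s_2)$ has a positive integral over this branch, so its class in the homology of the torus is not zero. Hence it has a non-zero intersection number with some $\delta_j$. The rest of the branch lies outside $\mathbb B$, so $\gamma_0\cdot\delta_j\neq0$. Comparing $\gamma_0$ with its transport, we see that $\delta_j$ lies in the span of the good loops. This span is invariant under the monodromy. Since the intersection graph is connected, it contains all four vanishing cycles.
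\end{proof}

\subsection{End of the proof}

Let $\scR$ be the ring of moderate families, each defined on some $\eps$-independent neighbourhood of the point $o$ with $\sigma=(-\Lambda,-\Lambda-1)$ and $u=0$, modulo the families that are negligible near $o$. Partial derivatives act on $\scR$ by the Cauchy estimates. By Borel's lemma, a formal Laurent series in $\eps$ defines an element of $\scR$, compatibly with products and derivatives.

Put $A=A_-\circ\Psi_-$ and $B=B_-\circ\Psi_-$. Let $\scL$ be the set of vector fields with coefficients in $\scR$ which annihilate $A/B$ in the localisation $\scR[1/B]$. It is an $\scR$-module and a Lie algebra. Let $\scA$ be the set of formal series $\phi$ at $z_*$ which commute with $\mathcal H$ and $C$, and for which the restriction of $X_\phi$ to the level belongs to $\scL$. This set contains $\eps$ and has the closure properties required in Proposition~\ref{pro:algebra}. It contains $\mathcal H$, because $\Psi_-$ carries $X_{\mathcal H}$ to $\eps^3X_H$. In the smooth case we use here that $X_HA_-$ vanishes at $z_-$ to order $k(\eps)-1$.

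Let $\gamma$ be a good loop. The series $\widehat S_\gamma$ commutes with $\mathcal H$ and $C$, since $\Phi_\gamma$ preserves them. Let $Y=O(\eps^7)$ be the restriction of $\eps^{10}X_{\widehat S_\gamma}$, written in the coordinates $(\sigma,u)$. All iterates of $\Phi_\gamma$ satisfy \eqref{eq:good}. Taylor's formula gives, for fixed integers $p\geq0$ and $N\geq2$,
\[
0\doteq B\,(A\circ\Phi_\gamma^p)-A\,(B\circ\Phi_\gamma^p)
=\sum_{l<N}\frac{p^l}{l!}\,(B\,Y^lA-A\,Y^lB)+O(\eps^N).
\]
Taking $p=0,\dots,N-1$ and inverting the Vandermonde matrix, we get $B\,YA-A\,YB=O(\eps^N)$. As $N$ is arbitrary, $Y\in\scL$, and so $\widehat S_\gamma\in\scA$.

By Lemma~\ref{lem:good} and Proposition~\ref{pro:algebra}, there are $\phi_1,\dots,\phi_D\in\scA$ whose Jacobian matrix has an invertible $D\times D$ minor. The Poisson matrix is invertible over formal Laurent series. Hence the matrix with columns $X_{\phi_1},\dots,X_{\phi_D}$ has a left inverse. These fields are tangent to the level, so the square matrix of their components in the coordinates $(\sigma,u)$ is invertible over $\scR$. Therefore $\scL$ contains every vector field.

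In particular, $\scL$ contains the pull-backs under $\Psi_-$ of the coordinate fields $\partial_i$ of the chart at $z_-$. So, for some integer $N$, the functions
\begin{equation}\label{eq:final}
B_-^{N}\,(B_-\partial_iA_--A_-\partial_iB_-)
\end{equation}
become negligible when composed with $\Psi_-$. Applying the same pull-backs repeatedly, we find that each derivative of \eqref{eq:final} tends to zero at the point $\Psi_-(o)=z_-+O(\eps)$.

In the smooth case, the derivatives of $A_-$ of orders $1,\dots,j$ at this point differ from those at $z_-$ by $O(\eps^{1/2})$. The latter form a vector of norm one. This contradiction proves the statement about $C^k$ integrals in Theorem~\ref{thm:flat}. The statement about $C^\infty$ integrals follows by density.

In the meromorphic case, the germs \eqref{eq:final} do not depend on $\eps$, and their Taylor series at $z_-$ vanish. So $F$ is constant near $z_-$, and by Proposition~\ref{pro:conn} it is constant on $\scM_{h,c}$. A first integral in a quasianalytic class is constant by Theorem~\ref{thm:flat} and the same proposition. Finally, the integral of Proposition~\ref{pro:smooth} is not constant, since $\scC\neq\emptyset$. This proves Theorem~\ref{thm:main}.\qed

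\appendix

\section{Proof of Lemma~\ref{lem:obs}}\label{app:obs}

For $n=4$ the vectors $R$ and $R^{(1)}$ are coordinates, and $C_0$ has critical points only if $d=3$ and $c=0$.

Let $N=n-2\geq3$. For $d=2$, the set $\{C_0=c\}$ is an affine bundle over the connected configuration space. For $d=3$ the same is true over the non-collinear configurations, and this part is dense. Indeed, the rest has dimension at most $4N-4<6N-9$, so it is nowhere dense among the regular points. The critical points are motions along a line, and they are limits of non-collinear planar states with $C_0=0$. By analyticity it thus suffices to find one regular point of $\{C_0=c\}$ with the spanning property.

With gravitational constant $G$ we have $\ddot R=G\,\mathcal F(Z)$, where
\[
\mathcal F=-(M_1+M_2)\,\Theta(R)+\sum_{j\geq3}M_j\bigl(\Theta(Z_j-Z_2)-\Theta(Z_j-Z_1)\bigr),\qquad\Theta(y)=\frac y{|y|^3},
\]
and $M_j$ are the outer masses. As $G\to0$, the functions $G^{-1}R^{(j+2)}$ converge to the derivatives of $\mathcal F$ along the free motion.

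Take the free motion of Lemma~\ref{lem:free}, and a variation $\delta Z(t)$, affine in $t$, for which $\delta R$ and $\delta\mathcal F$ vanish identically. Put $\zeta_j=\delta Z_j-\delta Z_1=\delta Z_j-\delta Z_2$. Then
\[
\sum_{j\geq3}M_j\bigl(\Theta'(Z_j-Z_2)-\Theta'(Z_j-Z_1)\bigr)\zeta_j=0 .
\]
Continuation in $t$ around a root of $|Z_j-Z_1|^2$ changes the sign of the term $\Theta'(Z_j-Z_1)\zeta_j$ and of no other. So this term vanishes. As $\Theta'$ is invertible, $\zeta_j=0$, and as the centre of mass is fixed, $\delta Z=0$.

Thus finitely many of the limit functions, together with $R$ and $R^{(1)}$, have differentials spanning the cotangent space. This persists for small $G$ and nearby states. Among these states there are regular ones with $C_0=\sqrt G\,c$. Dividing the momenta by $\sqrt G$ gives the required point.\qed

\section{Proof of Lemma~\ref{lem:rank}}\label{app:rank}

We put $\eps=0$ and replace $\widetilde W_{12}$ by $Q$. The periods and their brackets are $\scG$-invariant and depend analytically on $(e_1,e_2)$. So it suffices to find one pair $(e_1,e_2)$, with $e_i\wedge R\neq0$, at which the rank is maximal. We may also substitute functions already obtained into holomorphic functions, since by the Leibniz rule this does not enlarge the span of the differentials. We call $(K_i,\pi_i)$ the momenta and $(\sigma_i,e_i,R,v)$ the base variables. The symbol $O_k$ denotes terms of degree at least $k$ in the momenta.

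\subsection*{Three periods}

Put $\varsigma=\sigma^{1/3}$. From \eqref{eq:kepler},
\begin{align*}
\sigma&=s^3+\tfrac15\eta s^5+\tfrac2{105}\eta^2s^7+3|b|^2s+O_3,\\
s&=\varsigma-\tfrac1{15}\eta\varsigma^3+\tfrac2{175}\eta^2\varsigma^5-|b|^2\varsigma^{-1}+O_3,\\
x&=\bigl(\varsigma^2+\tfrac15\eta\varsigma^4-\tfrac3{175}\eta^2\varsigma^6-3|b|^2\bigr)e+\bigl(2\varsigma+\tfrac65\eta\varsigma^3\bigr)b+O_3 .
\end{align*}
Let $q$ be a symmetric bilinear form. The part of $q(x,x)$ of degree $0$ is $\varsigma^4q(e,e)$. The part of degree $1$ contains only $\varsigma^3$ and $\varsigma^6$. The part of degree $2$ is
\[
\varsigma^2\Bigl[\tfrac1{175}\eta^2\varsigma^6q(e,e)+\tfrac{16}5\eta\varsigma^3q(e,b)+4q(b,b)-6|b|^2q(e,e)\Bigr].
\]

Along the Kepler motions $\varsigma_i^3=t+\sigma_i$. At zero momenta the phase curve is $\varsigma_1^3-\varsigma_2^3=\tau$, and pairs of cube roots of unity act on it. Let $\mathsf a$ be the arc $\varsigma_1^3=\lambda\tau$, $\varsigma_2^3=(\lambda-1)\tau$, $0\leq\lambda\leq1$, which is real for real $\tau$. For $j,l\in\{1,2\}$ the chain
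\[
\gamma_{jl}=\frac19\sum_{\omega_1^3=\omega_2^3=1}\omega_1^{-j}\omega_2^{-l}\,(\omega_1,\omega_2)\mathsf a
\]
is a cycle, because each end of $\mathsf a$ is fixed by one factor of the group. For $\alpha,\beta\geq0$, the integral of $\varsigma_1^\alpha\varsigma_2^\beta\,\rmd t$ over $\gamma_{jl}$ equals that over $\mathsf a$ if $(\alpha,\beta)\equiv(j,l)$ modulo $3$, and it vanishes otherwise. Consequently
\[
S_{\gamma_{11}}=f+O_1,\qquad S_{\gamma_{21}}=g_1+O_3,\qquad S_{\gamma_{12}}=g_2+O_3 .
\]
Here, with $q(x,x)=Q(x,e_2,R+tv)$, $y=\eta_1\tau$ and $b=b_1$,
\begin{align}
f&=\tau^{11/3}\int_0^1\lambda^{4/3}(1-\lambda)^{4/3}q(e_1,e_1)\,\rmd\lambda,\label{eq:f}\\
g_1&=\tau^3\int_0^1\lambda^{2/3}(1-\lambda)^{4/3}\Bigl[\tfrac1{175}\lambda^2y^2q(e_1,e_1)+\tfrac{16}5\lambda y\,q(e_1,b)\notag\\
&\hspace{12em}+4q(b,b)-6|b|^2q(e_1,e_1)\Bigr]\rmd\lambda .\label{eq:g}
\end{align}
The form $g_2$ is obtained by exchanging the binaries and exchanging $\lambda$ with $1-\lambda$ in the explicit factors, with $y=-\eta_2\tau$.

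Let $\scB$ be the set of restrictions to zero momenta of the functions generated by the periods. It contains $f$. Let $\Phi,\Psi$ be two such functions, with restrictions $\phi,\psi$. The restriction of $\{\{S_{\gamma_{21}},\Phi\}_{\mathrm{in}},\Psi\}_{\mathrm{in}}$ is twice the polarisation of $g_1$, evaluated on the partial differentials of $\phi$ and $\psi$ with respect to $(\sigma_1,e_1)$. Recall that $\eta=\frac9{2\kappa}K$ and $b=-\frac3{2\kappa}\pi+O_2$. So $\scB$ is closed under the symmetric bilinear operation $\langle\phi,\psi\rangle_1$ for which $\langle\phi,\phi\rangle_1$ is the value of $g_1$ at
\begin{equation}\label{eq:subst}
y=3\tau\,\partial_{\sigma_1}\phi,\qquad b=-\nabla_{e_1}\phi .
\end{equation}
Likewise it is closed under $\langle\cdot,\cdot\rangle_2$, defined by $g_2$ with $y=-3\tau\partial_{\sigma_2}\phi$ and $b=-\nabla_{e_2}\phi$.

\subsection*{Expansion at a collinear configuration}

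Write
\[
R-\tfrac12(\sigma_1+\sigma_2)v=\rho\,e_0,\qquad\tau v=\rho(\nu e_0+w),\qquad e_i=a_i+\sqrt{1-|a_i|^2}\,e_0,
\]
where $|e_0|=1$ and $a_1,a_2,w\perp e_0$. With $\mu=\lambda-\frac12$ we have $R+tv=\rho\bigl((1+\mu\nu)e_0+\mu w\bigr)$. We expand at $a_1=a_2=w=0$, $\nu=0$, giving weight $1$ to $a_1,a_2,w$ and weight $2$ to $\nu$. The sign $\simeq$ means equality modulo terms of weight greater than $2$ and multiples of $|w|^2$. To this accuracy, on invariant functions the derivation $\tau\partial_{\sigma_1}$ acts by
\begin{equation}\label{eq:der}
\tau\mapsto\tau,\quad\log\rho\mapsto-\tfrac12\nu,\quad a_i\mapsto\tfrac12w,\quad w\mapsto w,\quad\nu\mapsto\nu .
\end{equation}
The formulae for $-\tau\partial_{\sigma_2}$ and $g_2$ follow from those for $\tau\partial_{\sigma_1}$ and $g_1$ by the symmetry
\begin{equation}\label{eq:sym}
(a_1,a_2,w,\nu)\mapsto(a_2,a_1,-w,-\nu).
\end{equation}

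Let $x_i^\parallel$ and $x_i^\perp$ be the components of $x_i$ along and across $R$. From \eqref{eq:Q}, up to terms of degree four in the $x_i^\perp$,
\[
|R|^5Q=(x_1^\parallel x_2^\parallel)^2-\tfrac12(x_2^\parallel)^2|x_1^\perp|^2-\tfrac12(x_1^\parallel)^2|x_2^\perp|^2-2x_1^\parallel x_2^\parallel\,x_1^\perp\cdot x_2^\perp .
\]
Put $Q_0=Q(e_1,e_2,\rho e_0)$, $k_1=3a_1+2a_2$ and $\zeta=\nu-(a_1+a_2)\cdot w$. Then
\begin{gather*}
Q_0\simeq\rho^{-5}\bigl(1-\tfrac32|a_1|^2-\tfrac32|a_2|^2-2a_1\cdot a_2\bigr),\\
q(e_1,e_1)\simeq Q_0(1-5\mu\zeta),\qquad q(e_1,b)\simeq\tfrac12Q_0(5\mu w-k_1)\cdot b,
\end{gather*}
and $q(b,b)=-\frac12Q_0|b|^2$ up to coefficients of weight at least $2$.

The density in \eqref{eq:f} is even in $\mu$. The normalised density in \eqref{eq:g} has first three moments $\frac5{12}$, $\frac29$ and $\frac{11}{81}$. Dropping positive constant factors, we get $f\simeq\tau^{11/3}Q_0$ and
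\begin{equation}\label{eq:gexp}
g_1\simeq\tau^3Q_0\Bigl[\tfrac2{1575}\bigl(1-\tfrac59\zeta\bigr)y^2+y\bigl(\tfrac19w-\tfrac23k_1\bigr)\cdot b-8|b|^2\Bigr].
\end{equation}
The part quadratic in $b$ is given only to weight $0$. This suffices, because $b$ will always have weight at least $1$. Note that $g_1$ and $g_2$ are non-degenerate near the collinear configuration.

For $\phi=\log f$, formulae \eqref{eq:subst} and \eqref{eq:der} give $y\simeq11+\frac{15}2\zeta$ and $b\simeq k_1$. Hence $N_i=\langle\log f,\log f\rangle_i$ satisfies
\[
N_1\simeq\tau^3Q_0\Bigl[\tfrac{242}{1575}+\tfrac{352}{2835}\zeta-\tfrac{46}3|k_1|^2+\tfrac{11}9k_1\cdot w\Bigr],
\]
and $N_2$ follows by \eqref{eq:sym}. So $\scB$ contains the function
\begin{align*}
\psi_0=\tfrac{242}{1575}\Bigl(\frac{N_1}{N_2}-1\Bigr)
&\simeq\tfrac{704}{2835}\zeta-\tfrac{230}3\bigl(|a_1|^2-|a_2|^2\bigr)+\tfrac{55}9(a_1+a_2)\cdot w\\
&=\tfrac{704}{2835}\nu-\tfrac{230}3\bigl(|a_1-\theta w|^2-|a_2+\theta w|^2\bigr),
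\end{align*}
where $\theta=\frac3{460}\bigl(\frac{55}9-\frac{704}{2835}\bigr)>0$. By homogeneity, $\psi_0$ depends only on $(a_1,a_2,w,\nu)$.

Let $\psi\in\scB$ be any function of these variables that vanishes at the origin. Then $\langle\psi,\psi\rangle_i/N_i$ and $\langle\log f,\psi\rangle_i/N_i$ are again such functions. By \eqref{eq:gexp}, up to a non-zero constant factor,
\begin{align}
\langle\psi,\psi\rangle_1/N_1&\simeq|\nabla_{a_1}\psi|^2,\label{eq:op1}\\
\langle\log f,\psi\rangle_1/N_1&\simeq\tfrac{22}{525}\,\tau\partial_{\sigma_1}\psi+\bigl(\tfrac{35}3k_1-\tfrac{11}{18}w\bigr)\cdot\nabla_{a_1}\psi .\label{eq:op2}
\end{align}
We now apply these operations and their images under \eqref{eq:sym}.
\begin{enumerate}
\item From $\psi_0$, operation \eqref{eq:op1} and its image give $\psi_1\simeq|a_1-\theta w|^2$ and $\psi_2\simeq|a_2+\theta w|^2$.
\item From $\psi_2$, operation \eqref{eq:op2} gives $\frac{22}{525}(1+2\theta)\,a_2\cdot w$. Symmetrically, $\psi_1$ gives a non-zero multiple of $a_1\cdot w$.
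\item From $\psi_1$, operation \eqref{eq:op2} gives $\frac{140}3a_1\cdot a_2$ plus a linear combination of $|a_1|^2$, $a_1\cdot w$ and $a_2\cdot w$.
\end{enumerate}
Taking linear combinations, with $\psi_0$ included, we find elements of $\scB$ with leading parts
\[
|a_1|^2,\quad|a_2|^2,\quad a_1\cdot a_2,\quad a_1\cdot w,\quad a_2\cdot w,\quad\nu .
\]

\subsection*{The rank}

Take $w=0$, $\nu=0$ and real non-zero $a_1,a_2$, linearly independent if $d=3$. At such a point the six polynomials above have rank $4$ for $d=2$ and rank $6$ for $d=3$, and the differential of $|w|^2$ vanishes. By weighted homogeneity, the corresponding elements of $\scB$ have at least this rank once $(a_1,a_2)$ is multiplied by a sufficiently small factor.

The functions $f$ and $N_1$ are $\tau^{11/3}\rho^{-5}$ and $\tau^3\rho^{-5}$ times non-vanishing functions of $(a_1,a_2,w,\nu)$, so they raise the rank by two. The rank of $\scB$ is therefore $4d-1-\ell$, which is the codimension of the $\scG$-orbit in the base.

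It remains to obtain the differentials of the momenta. A non-zero tangent vector to the $\scG$-orbit moves $\sigma_2$, $e_2$ or $R$, because $e_2\wedge R\neq0$. Hence the partial differentials of the functions $\phi\in\scB$ with respect to $(\sigma_1,e_1)$ span a space of dimension $d$. The bracket $\{S_{\gamma_{21}},\Phi\}_{\mathrm{in}}$ vanishes at zero momenta. Its linear part is, up to a non-zero factor, the pairing by $g_1$ of $(K_1,\pi_1)$ with this partial differential of $\phi$. Since $g_1$ is non-degenerate, the differentials of these brackets span $\rmd K_1$ and $\rmd\pi_1$. The same argument applies to the second binary. The total rank is $6d-1-\ell$, which is the codimension of the $\scG$-orbit.\qed

\end{document}
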